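# Néron models over bases of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every abelian variety over the function field of an excellent regular scheme has a Néron model as a smooth higher Artin stack, with no hypothesis on the reduction or the characteristic. Over any excellent normal base, a single coherent sheaf decides whether this stack exists. In characteristic zero this gives a necessary and sufficient condition for a Néron model to exist as an algebraic space. The condition always holds over regular surfaces and across normal crossings divisors, and it can fail over smooth threefolds. We also prove the conjecture of Holmes, Molcho, Orecchia and Poiret that log abelian varieties have the logarithmic Néron mapping property.

## 1. Introduction

Except in §6, $S$ is an excellent normal integral noetherian scheme with function field $K$, and $A$ is an abelian variety over $K$. A *Néron model* of $A$ is a smooth algebraic space $N/S$ with identifications

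$$N(T)=A(T_K),\qquad\text{functorial in smooth }S\text{-schemes }T.\tag{1}$$

As in [HMOP], $N$ need not be separated or quasi-compact. If $A$ extends to an abelian scheme over a regular dense open $U$, then $A(T_K)=A(T_U)$ by [BLR, 8.4/6], so this is the definition used there.

A *Néron stack* is a smooth Artin $n$-stack $N/S$, for some $n$, satisfying (1). Here an Artin $n$-stack is an $n$-truncated geometric stack [TV]. Thus $0$-stacks are algebraic spaces and $1$-stacks are ordinary algebraic stacks. By Lemma 4.1, a Néron stack is unique and is a commutative group object. In particular it equals the Néron model whenever the latter exists.

### Previous results

Néron and Raynaud proved existence when $\dim S=1$ [BLR]. In higher dimension, Holmes [Ho] showed that separated models can fail to exist, even after an alteration of the base. The known existence theorems concern special families:

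* Jacobians of nodal curves, over log regular bases [HMOP] and over regular bases [Po].
* Abelian schemes in characteristic zero with semi-abelian, "toric additive" reduction along a normal crossings divisor [Or].
* Projective Lagrangian fibrations with no nowhere reduced fibre [Ki].

Smooth group schemes over the whole base have also been constructed for Lagrangian fibrations [dCKS] and as Picard schemes of flat fibrations [KK]. Schnell [Sc] constructs complex analytic Néron models. For log abelian varieties, the Néron mapping property is conjectured in [HMOP, §7.3] and is restated as open in [OCJ, Conjecture 1].

### New results

**Theorem A.** *If $S$ is regular of dimension $d$, every abelian variety over $K$ has a Néron stack over $S$. It is an Artin $d$-stack. If $S$ is a $\mathbb Q$-scheme and $d\ge2$, it is an Artin $(d-2)$-stack, and this bound is sharp for every $d$.*

I do not claim that the bound $d$ is optimal in positive or mixed characteristic.

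For an affine open $\operatorname{Spec}R\subset S$, put

$$\mathfrak g(R)=\{c'(0)\;:\;c\in A(R[[t]]\otimes_RK),\ c(0)=0\}\subset\operatorname{Lie}A .$$

**Theorem B.**

1. *The modules $\mathfrak g(R)$ form a coherent sheaf $\mathfrak g$ with generic fibre $\operatorname{Lie}A$. At points of codimension one it is the Lie algebra of the classical Néron model. If $S$ is a $\mathbb Q$-scheme, $\mathfrak g$ is reflexive.*
2. *If the stalks of $\mathfrak g$ have projective dimension $\le n$, then $A$ has a Néron $(n+1)$-stack, which is an $n$-stack if $S$ is a $\mathbb Q$-scheme. Conversely, if $A$ has a Néron $n$-stack, the stalks of $\mathfrak g$ have projective dimension $\le n$.*
3. *$A$ has a Deligne–Mumford Néron stack if and only if $\mathfrak g$ is locally free. This stack is quasi-separated. Its stabilizers are finite $p$-groups at points of characteristic $p>0$, and are trivial at points of characteristic $0$.*

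So in characteristic zero, **$A$ has a Néron model if and only if the Lie algebra of its Néron model in codimension one extends to a vector bundle on $S$.**

**Corollary C.** *$A$ has a quasi-separated Néron model in each of the following cases.*

* (a) *$A$ extends to a semi-abelian scheme over $S$. More generally, étale locally on $S$, it does so over a normal, finite flat, generically Galois cover whose degree is invertible on $S$.*
* (b) *$S$ is a regular $\mathbb Q$-scheme and $A$ has good reduction outside a normal crossings divisor.*
* (c) *$S$ is a regular $\mathbb Q$-scheme, and $\dim S=2$ or $\dim A=1$.*
* (d) *$A$ is isogenous to $\operatorname{Pic}^0(X_K)$, where $X\to S$ is a flat projective morphism of smooth complex varieties with connected fibres.*

By (b) and resolution of singularities, over a variety of characteristic zero a Néron model always exists after a blow-up.

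**Theorem D.** *Let $\mathcal A$ be a log abelian variety over a log regular scheme $S$, and let $U\subset S$ be the locus where the log structure is trivial. Then $\mathcal A(T)\to\mathcal A(T_U)$ is bijective for every log smooth $T\to S$.*

The key to Theorem B is Lemma 2.3: the leading coefficient of any formal curve in the functor (1) is the tangent vector of another such curve. This gives the functor a deformation theory governed by $\mathfrak g$. In §§3–4 we resolve the functor by smooth schemes, in parallel with a projective resolution of $\mathfrak g$. The proof of Theorem D, in §6, is independent.

We use twice the **negativity lemma** [B+, §2]. Let $h$ be a projective birational morphism of normal excellent schemes, and $D$ a Cartier divisor with $-D$ relatively nef. If $h_*D\ge0$, then $D\ge0$.

## 2. The sheaf $\mathfrak g$

Let $S=\operatorname{Spec}R$, and write $M_K=M\otimes_RK$. Let $B$ be a torsion-free $R$-algebra essentially of finite type. For $t=(t_1,\dots,t_r)$, let $B\langle t\rangle$ be the henselization of $B[t]$ along $(t)$. It is the filtered colimit of the étale $B[t]$-algebras $C$ with $C/(t)=B$.

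By excellence and Popescu's theorem [SP, Tag 07GC], $B[[t]]$ is a filtered colimit of smooth $B$-algebras. We use three standard facts.

* **Hensel.** If $Q$ is smooth and affine over $R$, then $Q(B\langle t\rangle)\to Q(B[t]/(t)^m)$ is surjective.
* **Approximation.** Let $\Phi$ be a functor on $B\langle t\rangle$-algebras commuting with filtered colimits. Every element of $\Phi(B[[t]])$ agrees modulo $(t)^m$ with an element of $\Phi(B\langle t\rangle)$.
* **Separation.** Two $B[[t]]_K$-points of a separated $K$-scheme that agree modulo all powers of $(t)$ are equal, since $B[[t]]_K\subset B_K[[t]]$. The same holds after tensoring with a finite $K$-algebra.

For one variable $t$, set

$$\mathcal C(B)=\ker\big(A(B[[t]]_K)\to A(B_K)\big),\qquad \mathfrak g(B)=\{c'(0):c\in\mathcal C(B)\}\subset\operatorname{Lie}A\otimes_RB .$$

Adding curves and substituting $t\mapsto bt$ shows that $\mathfrak g(B)$ is a $B$-module. It is functorial in $B$. By approximation, each of its elements is the tangent vector of a curve in $A(B\langle t\rangle_K)$. Write $\mathfrak g=\mathfrak g(R)$.

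**Lemma 2.1.** *If $B$ is a localization of $R$, or is smooth over $R$, then $\mathfrak g(B)=\mathfrak g\otimes_RB$.*

*Proof.* The inclusion $\supset$ is clear.

*Localization.* Let $D$ be the normalization of $R$ in a finite separable extension $L/K$, and let $0\ne f\in D$. We show $\mathfrak g(D_f)=\mathfrak g(D)_f$ by Eisenstein's argument.

An element $v\in\mathfrak g(D_f)$ is tangent to some $c\in A(C_K)$, with $C$ étale over $D_f[t]$ and $C/(t)=D_f$. Choose $D_f$-algebra generators $t,y_1,\dots,y_m$ of $C$ with $y_i\in tC$. They satisfy equations $y_i=\lambda_it+h_i(t,y)$ over $D_f$, where all monomials of $h_i$ have degree $\ge2$. Substitute $t=f^{2M}u$ and $y_i=f^Mz_i$. For $M\gg0$ the equations

$$z_i=f^M\lambda_iu+f^{-M}h_i(f^{2M}u,f^Mz)$$

have coefficients in $D$. Solving recursively gives $z_i\in D[[u]]$. Hence $c(f^{2M}u)\in\mathcal C(D)$ and $f^{2M}v\in\mathfrak g(D)$.

Taking $D=R$ and passing to filtered colimits, which commute with henselization, proves the lemma for localizations.

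*Étale algebras.* By Zariski's main theorem we may assume that $B=D_f$. We must show that every $w\in\mathfrak g(D)$ lies in $\mathfrak g\otimes_RD_f$. Since $D[[t]]_K=L\otimes_KR[[t]]_K$, the trace $\operatorname{Res}_{L/K}A_L\to A$ maps $\mathcal C(D)$ to $\mathcal C(R)$. Thus $\operatorname{Tr}(bw)\in\mathfrak g$ for all $b\in D$.

Let $R'$ be a strict henselization of $D_f$ at a prime. It is also a strict henselization of $R$, and it is a direct factor of $D\otimes_RR'$, say with idempotent $e$. The image of $w$ in $\operatorname{Lie}A\otimes_RR'$ is $\operatorname{Tr}(ew)$, which lies in $\mathfrak g\otimes_RR'$. Conclude by faithful flatness.

*Smooth algebras.* Put $M=\operatorname{Lie}A/\mathfrak g$. Suppose that $v\in\mathfrak g(B)$ has nonzero image $\bar v\in M\otimes_RB$. Using a prime filtration of a finitely generated submodule, choose $M_1\subset M_2\subset M$ with $M_2/M_1\cong R/\mathfrak p$, such that $\bar v\in M_2\otimes B$ and its image $\beta\in B/\mathfrak pB$ is nonzero.

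The ring $B/\mathfrak pB$ embeds in the smooth $k(\mathfrak p)$-algebra $B\otimes k(\mathfrak p)$. So $\beta$ is nonzero at some closed point of this fibre with separable residue field. That point lifts to a homomorphism $B\to B'$ with $B'$ étale over $R$. The image of $\bar v$ in $M\otimes B'$ is then nonzero, contradicting the étale case. ∎

By Gabber's lemma [De], there is a projective, surjective, generically finite morphism $S'\to S$, with $S'$ normal and integral, such that $A_{K'}$ extends to a semi-abelian scheme $G'/S'$. Here $K'$ is the function field of $S'$.

A *formal curve* in a formal Lie group over a ring $\Lambda$ is a point with values in $t\Lambda[[t]]$. Let $B$ be smooth over $R$. Call a formal curve in $\hat A$ over $B_K$ *integral* if, for every affine open $\operatorname{Spec}R'\subset S'$, its pullback to $B\otimes_RK'$ comes from a formal curve in $\hat G'$ over $B\otimes_RR'$.

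**Lemma 2.2.** *Formal expansion identifies $\mathcal C(B)$ with the group of integral formal curves.*

*Proof.* Injectivity holds by separation.

Let $c\in\mathcal C(B)$. It comes from $A(C_K)$ for some smooth $B$-algebra $C$ mapping to $B[[t]]$. Let $\xi\in S'$ have codimension one. The Néron model of $A_{K'}$ over $\mathcal O_\xi$ has identity component $G'$ [BLR, 7.4/3]. Its mapping property, applied to $C\otimes_R\mathcal O_\xi$, shows that the coefficients of $c$ in formal coordinates on $G'$ lie in $B\otimes_R\mathcal O_\xi$. By normality of $S'\times_RB$, the curve is integral.

Conversely, an integral curve gives compatible $S'$-morphisms $S'\times_RB[t]/(t^m)\to G'$. Since $S'$ is proper over $R$ and $G'$ is separated and of finite type, they algebraize to a morphism $S'\times_RB[[t]]\to G'$ [EGA III, 5.4.1]. We obtain a point of $A(K'\otimes_KB[[t]]_K)$. Its two pullbacks to $K'\otimes_KK'\otimes_KB[[t]]_K$ agree modulo every power of $t$, so they agree. By faithfully flat descent, the point lies in $A(B[[t]]_K)$. ∎

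**Lemma 2.3 (leading terms).** *Let $B$ be smooth over $R$. Suppose that $c\in A(B[[t_1,\dots,t_r]]_K)$ vanishes modulo $(t)^n$, with $n\ge1$. Then its term of degree $n$, say $\sum_{|\alpha|=n}v_\alpha t^\alpha$, has all $v_\alpha\in\mathfrak g\otimes_RB$.*

*Proof.* Substituting $t_i=u_it$ and replacing $B$ by $B[u_1,\dots,u_r]$ reduces us to $r=1$. So $c\equiv vt^n \pmod {t^{n+1}}$. The assertion can be checked after tensoring with $\mathbb Z_{(p)}$ for each prime $p$. By Lemma 2.1 we may therefore assume that $R$ is a $\mathbb Z_{(p)}$-algebra.

We recall Cartier's operators on formal curves in a commutative formal Lie group over a $\mathbb Z_{(p)}$-algebra [Ha, §16]. Let $\mathrm{Fil}^j$ denote the curves vanishing modulo $t^j$.

* There are additive operators $V_mc=c(t^m)$ and $F_m$, with $F_mV_m=m$ and $F_m\mathrm{Fil}^j\subset\mathrm{Fil}^{\lceil j/m\rceil}$.
* Integers prime to $p$ act invertibly on each $\mathrm{Fil}^j$.
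* The projector $\varepsilon=\prod_{\ell\ne p}(1-\ell^{-1}V_\ell F_\ell)$ onto the $p$-typical curves preserves the filtration, preserves tangent vectors, and commutes with $V_p$.
* A $p$-typical curve in $\mathrm{Fil}^{p^k}$ equals $V_{p^k}$ of a unique curve. This follows from its expansion in a $p$-typical $V$-basis.

These operators commute with base change and with isomorphisms of formal groups.

Write $n=p^km$ with $p\nmid m$. For $c\in\mathrm{Fil}^n$, define $\theta(c)$ by

$$V_{p^k}\theta(c)=\varepsilon\, m^{-1}F_mc .$$

If $d$ is any formal curve with tangent vector $v$, then $c\equiv V_nd$ modulo $\mathrm{Fil}^{n+1}$. Hence $\varepsilon m^{-1}F_mc\equiv V_{p^k}\varepsilon d$ modulo $\mathrm{Fil}^{p^k+1}$. So $\theta(c)$ has tangent vector $v$.

The operator $\theta$ commutes with base change, so it takes integral curves to integral curves. By Lemma 2.2, $\theta(c)\in\mathcal C(B)$. Thus $v\in\mathfrak g(B)=\mathfrak g\otimes_RB$. ∎

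### Proof of Theorem B(1)

Lemma 2.2 gives $\mathfrak g\subset H^0(S',\operatorname{Lie}G')$, so $\mathfrak g$ is finitely generated. By Lemma 2.1 it defines a coherent sheaf with generic fibre $\operatorname{Lie}A$. Over a discrete valuation ring, every element of $\mathcal C(R)$ extends to the Néron model, by Popescu's theorem and the mapping property. Conversely, every tangent vector of that model at the origin is tangent to a curve. This identifies the stalks in codimension one.

Now suppose $\mathbb Q\subset R$, and let $v\in\operatorname{Lie}A$ be a nonzero vector lying in $\mathfrak g_{\mathfrak p}$ for every prime $\mathfrak p$ of height one. We must show $v\in\mathfrak g$.

Put $\omega=(\operatorname{Lie}G')^\vee$. After blowing up $S'$ and normalizing, the image of $v\colon\omega\to K'$ is an invertible fractional ideal $\mathcal O(-D)$. The Hodge bundle of a semi-abelian scheme over a smooth proper curve in characteristic zero is nef (Griffiths; see [Bo, Cor. 2.7]). If the generic fibre over the curve has a toric part, apply that theorem to the quotient by it: the toric part extends to a subtorus [FC, I.2.9], which splits on a finite cover. Therefore $-D$ is nef over $S$.

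Let $h\colon S'\to S''$ be the birational morphism to the normalization of $S$ in $K'$. A point of codimension one of $S''$ lies over a prime $\mathfrak p$ of height one. At that point, the base change of the identity component of the Néron model over $R_{\mathfrak p}$ maps to $G'$. Hence $h_*D\ge0$.

By the negativity lemma $D\ge0$, that is, $v\in H^0(S',\operatorname{Lie}G')$. The formal curve $\exp(tv)$ is then integral, and Lemma 2.2 gives $v\in\mathfrak g$. ∎

## 3. Admissible sheaves

Let $\mathrm{Sm}$ be the category of smooth affine $R$-schemes, with all $R$-morphisms and the étale topology. In this section $B$ and $B'$ denote smooth $R$-algebras. For a sheaf $F$ on $\mathrm{Sm}$, define $F(B\langle t\rangle)$ as the colimit over the étale $B[t]$-algebras defining $B\langle t\rangle$. Write $\Theta_Q$ for the relative tangent module of a smooth scheme $Q$.

An *admissible sheaf* consists of:

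* a smooth separated $K$-scheme $X$ of finite type;
* a subsheaf $F$ of $B\mapsto X(B_K)$;
* for each $x\in F(B)$, a finitely generated $B$-submodule $\mathcal T_x\subset x^*\Theta_X$ with $(\mathcal T_x)_K=x^*\Theta_X$.

These data must satisfy three axioms.

**(A1)** If $B\to B'$ sends $x$ to $x'$, the natural map identifies $\mathcal T_x\otimes_BB'$ with $\mathcal T_{x'}$, and $\operatorname{Tor}_i^B(\mathcal T_x,B')=0$ for $i>0$.

**(A2)** Suppose $x,y\in F(B\langle t\rangle)$ agree modulo $(t)^n$ as points of $X$, with $n\ge1$. Their difference modulo $(t)^{n+1}$, a form of degree $n$ with coefficients in $x(0)^*\Theta_X$, has coefficients in $\mathcal T_{x(0)}$.

Let $Q\in\mathrm{Sm}$ and $a\in F(Q)$. By Hensel and (A2) with $n=1$, the differential of $a_K\colon Q_K\to X$ restricts to a map $da\colon\Theta_Q\to\mathcal T_a$. Call $(Q,a)$ a *chart* if $da$ is surjective.

**(A3)** Every section of $F$ factors through a chart.

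We check (A3) by the following remark, which uses only (A1) and (A2).

$(*)$ *If $y\in F(B\langle t\rangle)$ and the derivatives $\partial y/\partial t_i(0)$ generate $\mathcal T_{y(0)}$, then $y(0)$ factors through a chart.*

Indeed, $y$ is defined over an étale $B[t]$-algebra $C$ with $C/(t)=B$. The cokernel of $dy$ vanishes modulo $(t)$, so it is killed by an element of $1+(t)$. Inverting that element gives a chart.

**Proposition 3.1.** *The sheaf $\mathcal N(B)=A(B_K)$ is admissible, with $X=A$ and $\mathcal T_x=\mathfrak g\otimes_RB$.*

*Proof.* We trivialize $\Theta_A$ by translations. Axiom (A1) holds because $B$ and $B'$ are flat over $R$. Axiom (A2) is Lemma 2.3 applied to $x-y$. For (A3), choose curves $c_i\in A(R\langle t\rangle_K)$ through $0$ whose tangent vectors generate $\mathfrak g$, and apply $(*)$ to $x+\sum c_i(t_i)$. ∎

For the rest of this section, $F$ is admissible and $(Q,a)$ is a chart.

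**Lemma 3.2 (lifting).** *Let $x\in F(B\langle t\rangle)$ and $q_m\in Q(B[t]/(t)^m)$, with $m\ge1$. Suppose $a_K(q_m)\equiv x$ modulo $(t)^m$. Then $q_m$ lifts to a point $q\in Q(B\langle t\rangle)$ with $a(q)=x$.*

*Proof.* Given a solution $q_n$ modulo $(t)^n$, lift it to $\tilde q\in Q(B\langle t\rangle)$. By (A2), the difference of $x$ and $a(\tilde q)$ in degree $n$ has coefficients in $\mathcal T_{x(0)}$. By (A1), this module is the image of $\tilde q(0)^*\Theta_Q$. Correcting $\tilde q$ in degree $n$ gives a solution $q_{n+1}$.

In the limit we obtain $\hat q\in Q(B[[t]])$. By separation, $a_K(\hat q)=x$ in $X(B[[t]]_K)$. Apply approximation to the functor

$$D\mapsto\{q\in Q(D):a_K(q)=x\text{ in }X(D_K)\}.$$

Since $F$ is a subsheaf of $X((-)_K)$, the resulting point satisfies $a(q)=x$ in $F$. ∎

Fix $T\in\mathrm{Sm}$ and $x\in F(T)$. Put $F'=Q\times_FT$ and $X'=Q_K\times_XT_K$. The scheme $X'$ is smooth because $a_K$ is smooth. For $y=(q,\tau)\in F'(B)$, define $\mathcal T'_y$ by the exact sequence

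$$0\to\mathcal T'_y\to q^*\Theta_Q\oplus\tau^*\Theta_T\xrightarrow{\,da-dx\,}\mathcal T_{a(q)}\to0 .\tag{2}$$

**Lemma 3.3.** *These data make $F'$ admissible.*

*Proof.* Axiom (A1) follows from (2) and (A1) for $F$.

For (A2), two points of $F'(B\langle t\rangle)$ that agree modulo $(t)^n$ in $X'$ also agree modulo $(t)^n$ in $Q\times T$, by flatness. So the coefficients of their difference lie in $(q^*\Theta_Q\oplus\tau^*\Theta_T)\cap y^*\Theta_{X'}$, where $y=(q,\tau)$ is their common value at $0$. This intersection is $\mathcal T'_y$.

For (A3), let $(u_i,v_i)$ generate $\mathcal T'_y$. Choose $\tau(t)\in T(B\langle t\rangle)$ lifting $\tau+\sum v_it_i$. By Lemma 3.2 with $m=2$, the point $q+\sum u_it_i$ lifts to $q(t)$ with $a(q(t))=x(\tau(t))$. Apply $(*)$ to $(q(t),\tau(t))$. ∎

**Lemma 3.4.** *If $da$ is bijective, then $F'$ is represented by a separated étale $T$-scheme of finite type.*

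*Proof.* We may assume $T$ connected. For $g\colon Y\to T$ in $\mathrm{Sm}$, a *lift over $Y$* will mean a point $q\in Q(Y)$ with $a(q)=g^*x$. The morphism $a_K$ is étale and separated, and a connected smooth $R$-scheme is integral. This gives:

(U) *If $Y$ is connected, two lifts over $Y$ that agree after pullback to a nonempty object of $\mathrm{Sm}$ are equal.*

Let $\bar E$ be the normalization of $T$ in the generic points of $X'$. It is finite over $T$. A lift over an étale $T$-scheme $V$ determines, and is determined by, a $T$-morphism $V\to\bar E$. The graph of this morphism is an irreducible component of the normal scheme $V\times_T\bar E$, so it is open. Hence the morphism lands in the étale locus $E_0$ of $\bar E/T$.

On the small étale site of $T$, the sheaf of lifts is thus a subsheaf of $E_0$. It is therefore represented by an open subscheme $E\subset E_0$. The universal lift gives a map $E\to F'$ on $\mathrm{Sm}$, which we show is an isomorphism.

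*Injectivity.* Suppose $Y$ is connected and two maps $Y\to E$ have the same image in $F'$. By (U), the two lifts over $E\times_TE$ agree on the component containing the image of $Y$. So the two projections to $E$ agree on that component.

*Surjectivity.* Let $q$ be a lift over $g\colon Y=\operatorname{Spec}B\to T$. We may work locally on $Y$. Using étale coordinates on $T$, identify the henselization of $Y\times T$ along the graph of $g$ with $\operatorname{Spec}B\langle t\rangle$. By Lemma 3.2, $q$ extends to a lift over an étale neighbourhood of the graph. That neighbourhood is smooth over $T$. So we may assume that $g$ is smooth and $Y$ is connected.

Let $W$ be the connected component of $Y\times_TY$ containing the diagonal. By (U), the two pullbacks of $q$ agree on $W$. Let $y$ be a geometric point of $Y$. The set $W_y$ is a nonempty open subset of the geometric fibre of $g$. Since $g$ is smooth, there are an étale $V\to T$ and a $T$-morphism $\sigma\colon V\to Y$ meeting $W_y$. Then

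$$\{(y',v)\in Y\times_TV:(y',\sigma(v))\in W\}$$

is an étale neighbourhood of $y$. On it, $q$ is the pullback of the lift $q\circ\sigma$ over $V$. So $q$ comes locally from $E$. ∎

## 4. Representability

Let $\rho$ denote restriction of étale sheaves of spaces from all affine $R$-schemes to $\mathrm{Sm}$. It preserves limits. It also preserves colimits: schemes étale over smooth schemes are smooth, so restriction commutes with sheafification. Part (a) below is well known; compare [EHKSY, Appendix A].

**Lemma 4.1.**

(a) *The functor $\rho$ is fully faithful on smooth Artin stacks over $R$.*

(b) *Let $F$ be a sheaf of sets on $\mathrm{Sm}$, and let $Q\to F$ be an epimorphism from a disjoint union of objects of $\mathrm{Sm}$. Suppose $Q\times_FQ=\rho Z_1$, where $Z_1$ is an Artin $n$-stack, smooth over $Q$ by both projections. Then $F=\rho N$ for a smooth Artin $(n+1)$-stack $N$ with smooth atlas $Q$ and $Q\times_NQ=Z_1$.*

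*Proof.* (a) Fix a stack $Y$. The class of stacks $Z$ for which $\operatorname{Map}(Z,Y)\to\operatorname{Map}(\rho Z,\rho Y)$ is an equivalence contains $\mathrm{Sm}$, by Yoneda, and is closed under colimits. A smooth $m$-geometric stack is the colimit of the Čech nerve of an atlas. The terms of that nerve are disjoint unions of smooth $(m-1)$-geometric stacks. Induct on $m$.

(b) The terms of the Čech nerve of $Q\to F$ are the restrictions of the smooth Artin $n$-stacks $Z_m=Z_1\times_Q\dots\times_QZ_1$. By (a), the $Z_m$ form a simplicial object. It is a groupoid object, because the groupoid conditions say that certain maps of smooth Artin stacks are equivalences, and this can be checked after $\rho$. The quotient $N$ of this smooth groupoid is an Artin $(n+1)$-stack with atlas $Q$ and $Q\times_NQ=Z_1$ [TV, §1.3.4]. Since $\rho$ preserves colimits, $\rho N=F$. ∎

**Proposition 4.2.** *Let $F$ be admissible, with all $\mathcal T_x$ projective. Then $F=\rho N$ for a smooth quasi-separated Deligne–Mumford stack $N$, and the charts form a smooth atlas. The stabilizers of $N$ are finite and contain no nontrivial element whose order is invertible in the residue field. If $\mathbb Q\subset R$, then $N$ is an algebraic space.*

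*Proof.* For a chart $(Q,a)$, the kernel of $da$ is a subbundle of $\Theta_Q$. So Zariski locally on $Q$ there is $z\colon Q\to\mathbb A^k$ such that $(da,dz)$ is bijective. Apply Lemma 3.4 to the admissible sheaf $F\times\mathbb A^k$. It shows that

$$Q\times_FT=Q\times_{F\times\mathbb A^k}(T\times\mathbb A^k)$$

is a separated étale scheme of finite type over $T\times\mathbb A^k$. It is therefore smooth over $T$, and unramified, separated and of finite type over $Q\times T$. By Lemma 4.1(b), $F=\rho N$ for an algebraic stack with unramified, separated, quasi-compact diagonal. In particular $N$ is Deligne–Mumford with finite stabilizers.

Let $V\to N$ be étale with $V$ affine. Let $I\subset V\times_NV$ be the equalizer of the two projections. Let $\gamma\in I(\bar k)$ be a stabilizer element at $v\in V(\bar k)$, of order invertible in the algebraically closed field $\bar k$. We claim that $I$ is smooth over $R$ at $\gamma$.

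Both projections $V\times_NV\to V$ are étale. So the stabilizer of $v$ acts on the set of lifts of $v$ to $V(D)$, functorially in artinian local $R$-algebras $D$ with residue field $\bar k$. The lifts of $\gamma$ to $I(D)$ correspond to the fixed points of $\gamma$. Along a small extension, the lifts of a fixed point form an affine space over $\bar k$, on which $\gamma$ acts affinely. Averaging gives a fixed lift. This proves the claim.

Let $I'\subset I$ be a smooth affine neighbourhood of $\gamma$. Since $N(I')=F(I')$ is a set, the tautological automorphism over $I'$ is trivial. Hence $\gamma=1$. Finally, a Deligne–Mumford stack with trivial stabilizers is an algebraic space. ∎

**Proposition 4.3.** *Let $F$ be admissible, with all $\mathcal T_x$ of projective dimension $\le n$. Then $F=\rho N$ for a smooth Artin $(n+1)$-stack $N$, and the charts form a smooth atlas. If $\mathbb Q\subset R$, then $N$ is an $n$-stack.*

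*Proof.* The case $n=0$ is Proposition 4.2. Let $n\ge1$, let $Q$ be a chart, and let $T\to F$ be any section. By Lemma 3.3 and (2), $F'=Q\times_FT$ is admissible with tangent modules of projective dimension $\le n-1$. By induction, $F'=\rho N'$ for an Artin $n$-stack $N'$, which is an $(n-1)$-stack if $\mathbb Q\subset R$.

Since $da$ is surjective, so is $\mathcal T'_y\to\tau^*\Theta_T$. Thus every chart of $F'$ maps to $T$ with surjective differential, and is smooth over $T$. Hence $N'\to T$ is smooth. Apply Lemma 4.1(b) to the disjoint union of all charts of $F$. ∎

**Proposition 4.4.** *Let $F$ be admissible, and suppose $F=\rho N$ for a smooth Artin $n$-stack $N$. Then all $\mathcal T_x$ have projective dimension $\le n$. If $N$ is Deligne–Mumford, they are projective.*

*Proof.* We first show that every smooth morphism $a\colon Q=\operatorname{Spec}C\to N$ is a chart. Let $v\in\mathcal T_a$. By (A3) and Hensel, there is $y\in F(C\langle t\rangle)$ with $y(0)=a$ and $y'(0)=v$. The pullback of $Q\to N$ along $y$ is smooth and has a section over $t=0$. After an étale cover $C\to C'$, this section lifts to an affine atlas, and so extends over $C'\langle t\rangle$. Thus $v$ lies étale locally in the image of $da$, and $da$ is surjective.

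Suppose that $a$ is étale, and let $u\in\ker da$. By Lemma 3.2 there is $q(t)\in Q(C\langle t\rangle)$ with $q(0)=\mathrm{id}$, $q'(0)=u$, and $a(q(t))$ constant. Lifts along an étale map are unique, so $u=0$. Hence $\mathcal T_a\cong\Theta_Q$. By (A1), this settles the Deligne–Mumford case, including $n=0$.

For $n\ge1$, a section $x\in F(T)$ lifts étale locally to some smooth $Q\to N$. The admissible sheaf $Q\times_FT$ is the restriction of the smooth $(n-1)$-stack $Q\times_NT$. Induction and (2) give the bound. ∎

### Proofs of Theorems A and B

For affine $S$, parts (2) and (3) of Theorem B follow from Proposition 3.1 and Propositions 4.2–4.4. By Lemma 4.1(a), the local solutions are unique up to contractible choice, so they glue over any $S$. The same lemma transports the group structure of $\mathcal N$ to $N$.

Let $S$ be regular of dimension $d\ge1$. By the Auslander–Buchsbaum formula, a torsion-free sheaf has projective dimension at most $d-1$, and a reflexive sheaf at most $\max(d-2,0)$. This gives Theorem A. Sharpness is Example 5.3. ∎

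## 5. Algebraic spaces and examples

**Lemma 5.1.** *Let $G/S$ be a smooth separated group algebraic space with $G_K=A$ and $\operatorname{Lie}G=\mathfrak g$. Then $A$ has a Néron model, which contains $G$ as an open subgroup.*

*Proof.* By Theorem B, the Néron stack $N$ exists and is Deligne–Mumford. Affine schemes étale over $G$ are charts, so $G\to N$ is smooth. For smooth $T$, the map $G(T)\to A(T_K)$ is injective. By Lemma 4.1(a), the diagonal $G\to G\times_NG$ is then an isomorphism. So $G\to N$ is an open immersion. The stabilizers of $N$ are thus trivial along the unit section, and by translation they are trivial everywhere. ∎

### Proof of Corollary C

(a) The assertion is étale local, by Lemma 2.1 and Theorem B. Let $f\colon S_1\to S$ be the cover, $\Gamma$ its Galois group, and $G_1$ the semi-abelian extension. The group $\Gamma$ acts on $G_1$, by uniqueness of semi-abelian extensions [FC, I.2.7].

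Following Edixhoven [Ed], put $G=(\operatorname{Res}_{S_1/S}G_1)^\Gamma$. This is separated, and it is smooth because $|\Gamma|$ is invertible. Its generic fibre is $A$, and its Lie algebra is $\operatorname{Lie}A\cap f_*\operatorname{Lie}G_1$. This contains $\mathfrak g$ by Lemma 2.2, and is contained in $\mathfrak g$ by smoothness of $G$. Apply Lemma 5.1.

(b) Étale locally, Abhyankar's lemma gives a regular Kummer cover $S_1\to S$ over which $A[3]$ is unramified. By Raynaud's criterion [SGA 7, IX.4.7], $A$ has semi-abelian reduction at the points of codimension one of $S_1$. Over a regular $\mathbb Q$-scheme, an abelian scheme on the complement of a normal crossings divisor with this property extends to a semi-abelian scheme [FC, V.6.7]. (That theorem fails in mixed characteristic [dJO]; we use it only over $\mathbb Q$.) Apply (a).

(c) On a regular scheme, a reflexive sheaf is locally free if the dimension is two or the rank is one.

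(d) In characteristic zero, isogenies induce isomorphisms on $\mathfrak g$. So take $A=\operatorname{Pic}^0(X_K)$ and $S=\operatorname{Spec}R$. By [KK, Theorem 1], $H^1(X,\mathcal O_X)$ is a projective $R$-module. We show that it equals $\mathfrak g$.

For $v\in H^1(X,\mathcal O_X)$, the classes $\exp(tv)$ algebraize to a line bundle on $X_{R[[t]]}$. Hence $v\in\mathfrak g$. Conversely, let $c\in\mathcal C(R)$. A positive multiple $mc$ is represented by a line bundle on $X_{R[[t]]_K}$. It extends to a line bundle $L$ on the regular scheme $X_{R[[t]]}$. Reducing $L\otimes(L|_{t=0})^{-1}$ modulo $t^2$ shows that $mc'(0)\in H^1(X,\mathcal O_X)$. ∎

**Proposition 5.2.** *If $S$ is a $\mathbb Q$-scheme and the Néron model $N$ exists, its fibrewise identity component $N^0$ is separated and of finite type.*

*Proof.* The subgroup $N^0$ is open [HMOP, Appendix A]. It is quasi-compact, because any quasi-compact open neighbourhood $W$ of the unit section in $N^0$ satisfies $W+W=N^0$.

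We check the valuative criterion for the unit section at the generic point of $S$. Let $V$ be the strict henselization of a discrete valuation ring of $K$ over $S$. We must show that the group $H$ of generically zero elements of $N^0(V)$ is trivial.

Choose an affine étale cover $W'\to N^0$. Each element of $H$ lifts to $W'(V)$. A lift is determined by its generic point, which lies in the finite scheme $W'_K\times_A0$. So $H$ is finite, say killed by $m$.

The space $N[m]$ is étale over $S$. Each $x\in H$ therefore factors through some $z\in N(Z)$, with $Z$ connected and étale over $S$. This $z$ vanishes at the generic point of $Z$, so $z=0$ by (1). ∎

**Example 5.3 (sharpness).** Let $d\ge3$. Let $R'$ be the section ring of an ample line bundle on a complex abelian variety $P$ of dimension $d-1$. It is normal of dimension $d$. Its depth at the vertex is $2$, since $H^1(P,\mathcal O_P)\ne0$. Choose a graded Noether normalization $R=\mathbb C[x_1,\dots,x_d]\subset R'$, with fraction fields $K\subset K'$.

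Let $E$ be a complex elliptic curve and $A=\operatorname{Res}_{K'/K}E_{K'}$. Then $A(R[[t]]_K)=E(R'[[t]]\otimes_{R'}K')$. Lemma 2.2, applied over $R'$, gives $\mathfrak g\cong R'$. This module has projective dimension $d-2$. So the Néron stack of $A$ over $\mathbb A^d$ is not a $(d-3)$-stack. In particular, $A$ has no Néron model, even a non-separated one.

**Example 5.4 (a toric base).** Let $R=\mathbb C[x^2,xy,y^2]$. Let $A$ be the quadratic twist of a constant elliptic curve by $\mathbb C(x,y)$. The anti-invariant part of the preceding computation identifies $\mathfrak g$ with the module of odd polynomials. This module is maximal Cohen–Macaulay and not free, so it has infinite projective dimension. Thus $A$ has no Néron stack, although it has good reduction away from the vertex.

**Example 5.5 (characteristic $p$).** This is an étale analogue of the counterexamples to purity for abelian schemes discussed in [dJO]. Let $k$ be algebraically closed of characteristic $p$. Take elliptic curves $E_1/k[[x]]$ and $E_2/k[[y]]$ with supersingular special fibres and with sections $P_1,P_2$ of order $p$.

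Over $R=k[[x,y]]$, let $\mathbb Z/p$ act on $G=E_1\times E_2$ by translation by $(P_1,P_2)$. The action is free over the punctured spectrum $V$ and trivial on the closed fibre. So $N=[G/(\mathbb Z/p)]$ is an abelian scheme over $V$; let $A$ be its generic fibre.

For $T$ smooth over $R$, every $\mathbb Z/p$-torsor on $T_V$ extends uniquely to $T$, by Zariski–Nagata purity. An equivariant map from it to $G$ extends by [BLR, 8.4/6]. Hence $N(T)=N(T_V)=A(T_K)$, and $N$ is the Néron stack. So the stabilizers in Theorem B(3) do occur, and Corollary C(c) fails for surfaces in characteristic $p$.

## 6. Log abelian varieties

All log schemes are fine and saturated (fs). We write $\bar M=M/\mathcal O^\times$ additively and order $\bar M^{\rm gp}$ by $\bar M$.

We use the following properties of a log abelian variety $\mathcal A/S$. The first three come from the definition [KKN2, §§2–4]. The fourth is the existence of proper models ([KKN4], with [KKN5, §10]).

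**(L1)** There is a semi-abelian subgroup scheme $G\subset\mathcal A$. Étale locally on $S$, there are lattices $X,Y$ and a pairing $X\times Y\to\bar M^{\rm gp}$ such that $\mathcal A/G$ is the sheaf of *bounded* homomorphisms $\varphi\colon X\to\bar M^{\rm gp}$, modulo the image of $Y$. Bounded means that at each geometric point, for each $x\in X$, there are $y,y'\in Y$ with $\langle x,y\rangle\le\varphi(x)\le\langle x,y'\rangle$.

**(L2)** Over a strict geometric point $s$, the group $G_s$ is an extension of an abelian variety $J$ by a torus, and we may take $X$ to be the character group of that torus. Let $G_{\log}$ be the pushout of $G_s$ along $\operatorname{Hom}(X,\mathcal O^\times)\to\operatorname{Hom}(X,M^{\rm gp})$. Then $\mathcal A_s=G_{\log}^{(Y)}/Y$. Here $G_{\log}^{(Y)}$ consists of the sections with bounded image in $\operatorname{Hom}(X,\bar M^{\rm gp})$, and $Y$ is embedded by a lift of the pairing. There is also a homomorphism $\lambda\colon Y\to X$ with finite cokernel such that $\langle\lambda y,y'\rangle$ is symmetric and $\langle\lambda y,y\rangle\ge0$.

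**(L3)** The diagonal of $\mathcal A$ is represented by finite morphisms.

**(L4)** Étale locally on $S$, there is a subsheaf $\mathcal P\subset\mathcal A$ represented by a proper algebraic space with fs log structure. It equals $\mathcal A$ over the locus where the log structure of $S$ is trivial.

By (L1), a section of $\mathcal A/G$ at a strict geometric point lifts to a section of $\mathcal A$ on an étale neighbourhood. Likewise, a section of $\mathcal A/G$ that vanishes at such a point vanishes on a neighbourhood.

### Proof of Theorem D

A log smooth scheme $T$ over $S$ is log regular [Ka, 8.2], and $T$ and $T_U$ have the same locus of trivial log structure. So it suffices to prove that $\mathcal A(S)\to\mathcal A(U)=G(U)$ is bijective for every log regular $S$. Recall that $S$ is normal and that $M_S=\mathcal O_S\cap j_*\mathcal O_U^\times$, where $j\colon U\to S$ is the inclusion [Ka, 4.1, 11.6].

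*Injectivity.* Suppose $a\in\mathcal A(S)$ vanishes on $U$. By (L3), its vanishing locus is a finite log scheme $W\to S$ with a section over $U$. By normality this extends to a section $\sigma$ of the underlying schemes. The image of $\sigma^*M_W\to\mathcal O_S$ consists of functions invertible on $U$, so it lies in $M_S$. Hence $\sigma$ is a section of log schemes, and $a=0$.

*Reduction for surjectivity.* By injectivity, we may extend $a\in G(U)$ étale locally near a geometric point $s$. Let $\hat S$ be the completed strict localization at $s$. Suppose that $a$ extends over $\hat S$. Lift the class of the extension in $(\mathcal A/G)(s)$ to a section $b$ of $\mathcal A$ near $s$. Then $a-b$ extends to $G(\hat S)$.

This extension descends to the strict localization, because $G$ is separated and $U$ stays schematically dense after flat base change. It then spreads out to an étale neighbourhood. So we may assume that $S$ is complete and strictly local, with closed point $s$. Put $P=\bar M_s$.

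Let $S_1\to S$ be the log blow-up given by a regular projective subdivision $\Sigma$ of the dual cone of $P$. Then $S_1$ is regular [Ka, §10]. By (L4) and Chow's lemma, there is a projective birational morphism $g\colon S'\to S_1$, with $S'$ normal and $g$ an isomorphism over $U$, such that $a$ extends to $S'\to\mathcal P$.

Give $S'$ the log structure $M'$ pulled back from $\mathcal P$. It is trivial on $U$, and $a$ extends to $\mathcal A(S',M')$. Let $Z$ be the closed fibre of $S'\to S$. It is proper and connected.

**Step 1: the topology of $Z$.** Let $\ell$ be a prime invertible on $S$. By proper base change and normality,

$$H^1(Z,\mathbb Z/\ell)=H^1(S',\mathbb Z/\ell)\subset H^1(U,\mathbb Z/\ell).$$

By logarithmic purity [Il, 7.6], the last group consists of the Kummer classes of elements $m\in P^{\rm gp}$. If such a class is unramified on $S'$, the order of $m$ along every boundary divisor of $S_1$ is divisible by $\ell$. The rays of a maximal cone of $\Sigma$ form a basis of the dual lattice, so $m\in\ell P^{\rm gp}$. Hence $H^1(Z,\mathbb Z/\ell)=0$. This has two consequences.

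* Every $Y$-torsor on $Z$ is trivial. Indeed, a nontrivial $\mathbb Z$-torsor is induced from a connected $k\mathbb Z$-torsor with $k\ne0$, which has a connected $\mathbb Z/\ell$-quotient.
* Every morphism $h\colon Z\to J$ has a single point as its image. Indeed, $h$ lifts through $[\ell^n]\colon J\to J$ for all $n$. For a symmetric ample $L$ on $J$, the degree of $h^*L$ on any curve is then divisible by all $\ell^{2n}$, so it is zero.

**Step 2: the tropical part of $a$ comes from $S$.** By Step 1, $a|_Z$ lifts to $\tilde a\in G_{\log}^{(Y)}(Z)$. Let $h\colon Z\to J$ be its image in $J$. Using proper base change, let

$$\varphi\colon X\to H^0(Z,\bar M'^{\rm gp})=H^0(S',\bar M'^{\rm gp})$$

be its tropical part. Each $\varphi(x)$ defines a Cartier divisor $D_x$ on $S'$, supported outside $U$.

Let $L_x$ be the line bundle on $J$ obtained by pushing out $G_s$ along $x$. The section $\tilde a$ trivializes the $M'^{\rm gp}$-torsor induced by $h^*L_x$, and the class of this trivialization in $\bar M'^{\rm gp}$ is $\varphi(x)$. So $\mathcal O(D_x)|_Z\cong h^*L_x^{\pm1}$, which has degree zero on every curve.

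The negativity lemma, applied to $\pm(D_x-g^*g_*D_x)$, gives $D_x=g^*g_*D_x$. The boundary divisor $g_*D_x$ corresponds to an integral piecewise linear function on $\Sigma$. Its bend along an interior wall is its degree on the corresponding projective line in the closed fibre of $S_1$, and that degree is zero. The function is therefore linear. Thus there is a homomorphism $m\colon X\to P^{\rm gp}$ with $D_x=\operatorname{div}m(x)$ on $S'$.

**Step 3: $m$ is bounded.** Let $v\colon P\to\mathbb N$ be the valuation of a facet of $P$. The strict transform in $S'$ of the corresponding boundary divisor meets $Z$. Boundedness of $\varphi$ at a point of the intersection gives $v\langle x,y\rangle\le v(m(x))\le v\langle x,y'\rangle$ for some $y,y'$. In particular, $v(m(x))=0$ whenever $v\langle x,Y\rangle=0$.

Given $x$, choose $y$ such that $\lambda y$ is a positive multiple of $x$. The form $v\langle\lambda\,\cdot,\cdot\rangle$ is symmetric and positive semidefinite. So $v\langle x,y\rangle\ge0$, with equality only if $v\langle x,Y\rangle=0$. The monoid $P$ is cut out by the finitely many inequalities $v\ge0$. Hence, for $k\gg0$,

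$$\langle x,-ky\rangle\le m(x)\le\langle x,ky\rangle .$$

So $m$ defines an element of $(\mathcal A/G)(s)$. Lift it to $b\in\mathcal A(S)$. It remains to extend $c=a-b\in G(U)$ to $S$.

**Step 4: $c$ extends to a morphism $S'\to G$.** Let $z$ be a geometric point of $Z$. The class of $c$ in $\mathcal A/G$ at $z$ is represented by $\varphi-m$. Its values map to zero in the group of germs of Cartier divisors at $z$.

Let $P'$ be the saturation of the image of $\bar M'_z$ in that group. By normality, $P'$ consists of effective divisors and $P'^{\rm gp}$ is free. Lifting a basis of $P'^{\rm gp}$ to rational functions defines an fs log structure $M''$, with chart $P'$, on an étale neighbourhood $V$ of $z$. After shrinking $V$, it is trivial over $U$ and receives a map from $M'$.

The class of $c$ vanishes at $z$ in $(V,M'')$. So $c$ lies in $G$ on a neighbourhood of $z$. These neighbourhoods cover $S'$, because $S'$ is proper over the local scheme $S$. The extensions glue because $G$ is separated.

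**Step 5: descent to $S$.** By Step 1, $c(Z)$ lies in a single fibre of $G_s\to J$. That fibre is affine and $Z$ is proper and connected, so $c(Z)$ is a point. The preimage of an affine open neighbourhood of this point in $G$ contains $Z$, so it is all of $S'$. Therefore $c$ factors through $\operatorname{Spec}H^0(S',\mathcal O_{S'})=S$. Then $b+c\in\mathcal A(S)$ extends $a$. ∎
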